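\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convex polytopes with no periodic thinnest covering by translates in every dimension $d\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every dimension $d\ge4$, we construct a convex polytope whose translative covering density is not attained by any periodic covering.
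We also exhibit a thinnest covering by this polytope. It consists of parallel columns whose relative offsets follow an irrational rotation.
In dimension three, we show that for every $N$ there is a convex body for which no union of at most $N$ cosets of a lattice gives a thinnest covering.
The proofs allocate volume to the Delaunay triangles of planar sections and require no computer assistance.
\end{abstract}

\section{Introduction}

Two recent preprints~\cite{openaiA,openaiB} show that every convex body in $\R^d$ has a lattice covering of density $O(d\log d)$, and that this order cannot be improved even with arbitrary translates; see also~\cite{liliu}.
For an individual body, the structure of the thinnest coverings is much less understood.
It is a well-known problem whether the optimal covering density of a body is attained by a periodic arrangement, and there are few convex bodies for which the answer is known~\cite{fkk}.
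In this paper, we study the problem for coverings by translates, and we answer it negatively in every dimension $d\ge4$ (Theorem~\ref{thm:main}).

The classical results all point the other way.
In the plane, some lattice covering is thinnest among all coverings by translates if the convex body is centrally symmetric~\cite{ft,br}, a triangle~\cite{jan}, or more generally quarter-convex~\cite{sx}, and this is conjectured for all planar convex bodies.
In any dimension, a convex body that tiles by translations also tiles by a lattice~\cite{venkov,mcmullen}.
Consequently, the aperiodic translational tiles of Greenfeld and Tao~\cite{gt} have no convex counterpart, and a convex example must come from an optimization problem whose value is not known in advance.
We are not aware of a published example in any dimension.

Our polytope is a small perturbation of the product of a polygon with a cube.
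The thinnest coverings by the product are very flexible: one may place columns over a hexagonal lattice and shift each column independently.
We perturb the body near six directions of the polygon, so that the optimal density can still be computed exactly, while the shifts of any three adjacent columns must satisfy a system of inequalities.
The system is solvable, but it forces one of the offsets between adjacent columns to take infinitely many values.
In dimension three, a simpler perturbation shows that the period of a thinnest covering cannot be bounded (Theorem~\ref{thm:three}).

Several ingredients have precedents.
Bounding the density of a planar covering by means of inscribed triangles goes back to Bambah and Rogers~\cite{br}.
Distributing volume among local configurations and studying the equality case of a local inequality is the scheme of Hales' proof of the Kepler conjecture~\cite{hales}; it is combined with a Peierls estimate for defects in~\cite{he}, whose term \emph{volume allocation} we use.
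First-order perturbations of a body with a known optimal lattice covering were used by Kallus~\cite{kallus}, and Kari~\cite{kari} enforced aperiodicity of tilings through a map without periodic orbits.
The proofs below do not depend on these works.

\begin{remark}
We do not decide whether some convex body in $\R^3$ has no periodic thinnest covering by translates, and our results do not bear on the planar conjecture.
\end{remark}

\section{Volume allocations and aperiodicity}

\subsection{The setting}
\label{sec:setting}

Let $K\subset\R^d$ be a convex body.
A locally finite set $X$ is a \textbf{covering} for $K$ if $X+K=\R^d$.
Its density is $\vol(K)\limsup_{R\to\infty}(2R)^{-d}\,\#(X\cap[-R,R]^d)$.
The infimum of the densities is denoted by $\vartheta_T(K)$, and a covering that attains it is \textbf{thinnest}.
A covering is \textbf{periodic} if it is the union of finitely many, say $M$, cosets of a full-rank lattice $\Lambda$.
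We then write
\begin{equation}
V(X):=\det\Lambda/M,
\end{equation}
so that the density is $\vol(K)/V(X)$.
Given any covering, we may repeat periodically the translates that meet a large cube. Hence $\vartheta_T(K)$ is also the infimum of the densities of periodic coverings.

We write $\{t\}$ for the fractional part of $t$, and $\nm{t}$ for the distance from $t$ to $\Z$. Note that $\nm{\cdot}$ is concave on $[0,1]$.
Fix unit vectors $n_1,n_2,n_3\in\R^2$ with sum zero.
Let $H$ be the hexagon with vertices $\pm n_k$, and $A:=3\sqrt3/2$ its area.
It is the Voronoi cell of the lattice
\begin{equation}
\Gamma:=\Z a+\Z b,\qquad a:=n_1-n_3,\quad b:=n_3-n_2.
\end{equation}
The \textbf{level} of $ia+jb\in\Gamma$ is $i+j$.
There are two \textbf{frames}, indexed by a sign $\lambda$:
\begin{equation}
(m_1,m_2,m_3):=
\begin{cases}
(n_1,n_2,n_3)&\text{if }\lambda=+1,\\
(-n_2,-n_1,-n_3)&\text{if }\lambda=-1.
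\end{cases}
\end{equation}
Every Delaunay triangle of $\Gamma$ has vertices $z_k=o-m_k$ for a unique frame, where $o$ is its center. Its sides are
\begin{equation}
\label{eqn:sides}
z_2-z_1=a+b,\qquad
(z_3-z_1,\,z_2-z_3)=
\begin{cases}
(a,b)&\text{if }\lambda=+1,\\
(b,a)&\text{if }\lambda=-1.
\end{cases}
\end{equation}
In both frames, $z_1,z_3,z_2$ have consecutive levels $\ell,\ell+1,\ell+2$.

We now describe the volume allocation.
Write points of $\R^d$ as $(p,y)\in\R^2\times\R^{d-2}$, and call $y$ the \textbf{height}.
Suppose that $K$ lies in the product of $[0,1]^{d-2}$ with the disc of radius $R$ about the origin, and let $K_y:=\{p:(p,y)\in K\}$.
Let $X$ be a periodic covering.
A point $x=(z_x,y_x)\in X$ is \textbf{present} at height $y$ if its \textbf{local height} $y-y_x$ lies in $[0,1]^{d-2}$.
We call $z_x$ its \textbf{site} and $z_x+K_{y-y_x}$ its \textbf{section}.
If several present points have the same site, we keep the lexicographically first and call the others \textbf{redundant} at that height.

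Let $\cD(y)$ be the Delaunay triangulation of the sites present at height $y$, where non-triangular faces are triangulated from their lexicographically first vertex.
We regard its triangles as triples $\tau$ of points of $X$, and denote by $|\tau|$ the area spanned by the three sites.
Since the sections cover the plane, every circumradius is at most $R$, and so $|\tau|\le R^2A/2$.
Let $E_\tau$ be the closed box of heights at which all points of $\tau$ are present.
The \textbf{weight} $w(\tau)$ is the measure of $\{y:\tau\in\cD(y)\}$, and the volume allocated to $\tau$ is $w(\tau)|\tau|$.
Sums over points or triples are always taken modulo $\Lambda$, and have finitely many non-zero terms.

\begin{lemma}
\label{lem:allocation}
Let $W_0$ be the sum over $x$ of the measure of the set of heights at which $x$ is redundant. Then
\begin{equation}
\label{eqn:allocation}
\det\Lambda-MA=\sum_\tau w(\tau)\bigl(|\tau|-A/2\bigr)-AW_0.
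\end{equation}
\end{lemma}

\begin{proof}
The triangles tile the plane at every height, so $\sum_\tau w(\tau)|\tau|=\det\Lambda$.
Summing their angles first by triangles and then by vertices gives $\pi\sum_\tau w(\tau)=2\pi(M-W_0)$.
\end{proof}

\subsection{The polytope}
\label{sec:polytope}

Let $d\ge4$, and denote the first two coordinates of the height by $t$ and $s$.
Put $\kappa=\sigma=1/100$, and fix an \emph{irrational} number $\gamma\in(0,\sigma)$.
For each $\lambda=\pm1$ and $t,s\in[0,1]$, define
\begin{equation}
\label{eqn:g}
\begin{aligned}
g_1(t,s)&:=\min\bigl\{10\nm{s}-3+\kappa(t-\gamma),\ \ s-\tfrac35-\kappa(t-\gamma),\ \ \kappa(\sigma-\lambda t)\bigr\},\\
g_2(t,s)&:=\min\bigl\{10\nm{s}-3+\kappa t,\ \ \tfrac25-s-\kappa t,\ \ \kappa\lambda t\bigr\},\\
g_3(s)&:=\min\bigl\{20\nm{s},\ \ \tfrac{13}5+2\nm{s}\bigr\}.
\end{aligned}
\end{equation}
These functions are concave, and they take the same values at $s=0$ and $s=1$. Next, set
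\begin{equation}
\begin{gathered}
c(t):=\min\{1,\nm{t}/\sigma\},\qquad G_k(t,s):=\frac{41}8+\frac{g_k(t,s)}{40}\quad(k=1,2),\\
\rho(t,s):=\max\Bigl\{1,\ \frac{41}{28}-\frac{g_3(s)}{280}-\nm{t}\Bigr\}.
\end{gathered}
\end{equation}
Since $-3.1<g_1,g_2\le2\kappa$ and $0\le g_3\le3.6$, we have
\begin{equation}
\label{eqn:ranges}
5.04<G_k<5.13,\qquad \rho=1\ \text{ if }\nm{t}\ge0.47,\qquad \rho>1\ \text{ if }\nm{t}<0.45.
\end{equation}

Given a frame, we describe $v\in\R^2$ by its coordinates $v_k:=\ip{v}{m_k}$, which have sum zero.
Define three convex subsets of the plane, depending on the frame and on $(t,s)$, by
\begin{equation}
\label{eqn:C}
\begin{aligned}
C_1:&\quad 3v_1+v_2\le1+2c(t), &&3v_1+v_3\le3c(t)-1, &&5v_1+2v_2\le G_1(t,s),\\
C_2:&\quad 3v_2+v_1\le1+2c(t), &&3v_2+v_3\le3c(t)-1, &&2v_1+5v_2\le G_2(t,s),\\
C_3:&\quad 3v_3+v_1\le0, &&3v_3+v_2\le0, &&v_3\le-\rho(t,s).
\end{aligned}
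\end{equation}
For $\varepsilon>0$, let
\begin{equation}
\label{eqn:K}
K:=\bigl\{(p,y)\in\R^2\times[0,1]^{d-2}:\ p\in m_k+\varepsilon C_k\text{ for both frames and }k=1,2,3\bigr\}.
\end{equation}
Every right-hand side in~\eqref{eqn:C} is a minimum of finitely many affine functions of $(t,s)\in[0,1]^2$. Thus $K$ is a convex polytope for small $\varepsilon$.

We record two properties of its sections.
Let $B$ be the polygon defined by $\ip{p-m_k}{3m_k+m_l}\le0$ for both frames and all $k\ne l$.
The vector $3m_k+m_l$ makes an angle of about $19.1^\circ$ with $m_k$. So $B$ is a dodecagon with vertices $\pm n_k$ and six more vertices inside the open unit disc. From~\eqref{eqn:C},
\begin{equation}
\label{eqn:outer}
K_y\subset(1+2\varepsilon)B.
\end{equation}
Furthermore, each inequality defining $m_k+\varepsilon C_k$ has a normal at an angle less than $30^\circ$ from $m_k$.
As $\varepsilon\to0$, it converges to a half-plane that contains $H$ and whose boundary meets $H$ only at $m_k$. This gives the following.

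\begin{lemma}
\label{lem:inner}
Every compact subset of $H$ containing no vertex of $H$ has a fixed neighborhood that lies in every $K_y$ for all small $\varepsilon$.
Moreover, for small $\varepsilon$ and $|v|\le2$, we have $m_k+\varepsilon v\in K_y$ if and only if $v\in C_k$.
\end{lemma}

The functions~\eqref{eqn:g} are chosen for the sake of the next lemma.

\begin{lemma}
\label{lem:g}
Let $t_1,t_2,s_1,s_2,s_3,\omega\in[0,1]$ and $\Delta:=t_1-t_2$. Then
\begin{align}
g_1(t_1,1)+g_2(t_2,\omega)+g_3(s_3)&\le2\nm{s_3}-\omega+\kappa(\Delta-\gamma),\label{eqn:end1}\\
g_1(t_1,1-\omega)+g_2(t_2,0)+g_3(s_3)&\le2\nm{s_3}-\omega-\kappa(\Delta-\gamma),\label{eqn:end2}\\
g_1(t_1,s_1)+g_2(t_2,s_2)+g_3(0)&\le\kappa(\sigma-\lambda\Delta).\label{eqn:end3}
\end{align}
Equality holds in~\eqref{eqn:end1} and~\eqref{eqn:end2} if $|\omega-\frac23|\le0.02$ and $\nm{s_3}\ge\frac14$.
It holds in~\eqref{eqn:end3} if $|s_1-\frac23|\le0.01$ and $|s_2-\frac13|\le0.01$.
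\end{lemma}

\begin{proof}
Bound $g_1,g_2,g_3$ by the entries of the minima~\eqref{eqn:g} numbered $(1,2,2)$, $(2,1,2)$ and $(3,3,1)$, respectively. In the stated ranges, these entries are the smallest ones.
\end{proof}

\subsection{Aperiodicity}

We can now state the main result.
We prove it by constructing a covering with volume $A$ per point, showing that no periodic covering does better, and then excluding equality.

\begin{theorem}
\label{thm:main}
Let $d\ge4$, and let $\varepsilon>0$ be sufficiently small.
The polytope~\eqref{eqn:K} satisfies $\vartheta_T(K)=\vol(K)/A$, and this value is attained.
Every periodic covering by translates of $K$ has strictly larger density.
\end{theorem}

\begin{remark}
The lattice covering density of a convex body is always attained. So it is strictly larger than $\vartheta_T(K)$ for these polytopes.
\end{remark}

For three points numbered $1,2,3$, we write $t_k,s_k$ for the first two coordinates of the local height of the $k$th point.
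We abbreviate $c_k:=c(t_k)$. The symbols $g_k$, $G_k$, $C_k$ are understood to be evaluated at the $k$th point, and $\rho$ at the third.

\subsubsection{A covering with volume $A$ per point}

\begin{proposition}
\label{prop:covering}
For small $\varepsilon$, there is a covering for $K$ of density $\vol(K)/A$.
\end{proposition}

\begin{proof}
We first choose sequences $(\Delta_\ell)_{\ell\in\Z}$ and $(r_\ell)_{\ell\in\Z}$ with
\begin{equation}
\label{eqn:rotation}
\Delta_{2j}=\Delta_{2j+1}\in\{-\sigma,\sigma\},\qquad r_{\ell+1}-r_\ell=\kappa(\Delta_\ell-\gamma),\qquad |r_\ell-\tfrac13|\le4\kappa\sigma.
\end{equation}
To do so, start from $r_0=\frac13$ and proceed in both directions, two steps at a time, always choosing the sign that moves $r$ towards $\frac13$. This is possible because $0<\gamma<\sigma$.
Put $\xi_{2j}:=0$ and $\xi_{2j+1}:=\Delta_{2j}$, so that $\xi_\ell+\xi_{\ell+1}=\Delta_\ell$.
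Choose $Y_\ell\in\R^{d-2}$ with
\[
Y_{\ell+1}-Y_\ell=(\tfrac12+\xi_\ell,\,-r_\ell,\,0,\dots,0).
\]
Let $X_*$ be the union over $z\in\Gamma$ of the columns $\{z\}\times(Y_\ell+\Z^{d-2})$, where $\ell$ is the level of $z$.
It has the required density, and we show that it is a covering.

Fix a height, and choose one present point in each column.
Consider a Delaunay triangle of $\Gamma$ with center $o$ whose first vertex has level $\ell$.
With $r:=r_\ell$ and $q:=r_{\ell+1}$, its local heights satisfy, modulo $1$,
\begin{equation}
\label{eqn:offsets}
t_1-t_3\equiv\tfrac12+\xi_\ell,\quad t_3-t_2\equiv\tfrac12+\xi_{\ell+1},\quad t_1-t_2\equiv\Delta_\ell,\quad s_1\equiv s_3-r,\quad s_2\equiv s_3+q.
\end{equation}
It suffices to find $v\in C_1\cap C_2\cap C_3$ with $|v|\le2$.
Indeed, $o+\varepsilon v$ then lies in all three sections by Lemma~\ref{lem:inner}.
Moving every vertex $o$ of the tiling $\Gamma+H$ to the corresponding point $o+\varepsilon v$ gives a tiling by hexagons, each of which lies in a section by convexity.

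Suppose first that $\rho=1$.
Since $\nm{t_1}+\nm{t_2}\ge\nm{\Delta_\ell}=\sigma$, we have $c_1+c_2\ge1$.
Then the vector with coordinates $(c_1,1-c_1,-1)$ satisfies all nine inequalities~\eqref{eqn:C}.

Suppose now that $\rho>1$, so that $\nm{t_3}<0.47$.
By~\eqref{eqn:offsets}, $\nm{t_1},\nm{t_2}>\sigma$. Hence $c_1=c_2=1$, and $t_1-t_2=\Delta_\ell$ as real numbers.
Define $v$ by $5v_1+2v_2=G_1$ and $2v_1+5v_2=G_2$.
By~\eqref{eqn:ranges}, $0.7<v_1,v_2<0.75$, so only the inequality $v_3\le-\rho$ needs checking.
As $-7v_3=G_1+G_2$ and $7\rho\le\frac{41}4-\frac{g_3}{40}$, it follows from
\begin{equation}
\label{eqn:gsum}
g_1(t_1,\{u-r\})+g_2(t_2,\{u+q\})+g_3(\{u\})\ge0\qquad\text{for all }u\in\R.
\end{equation}
The left side of~\eqref{eqn:gsum} is continuous and $1$-periodic in $u$, and it is concave between consecutive points of $\{r,-q,0\}+\Z$.
By the equality cases of Lemma~\ref{lem:g}, its values at $r$, $-q$ and $0$ are
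\[
r-q+\kappa(\Delta_\ell-\gamma),\qquad q-r-\kappa(\Delta_\ell-\gamma),\qquad \kappa(\sigma-\lambda\Delta_\ell).
\]
By~\eqref{eqn:rotation}, the first two vanish and the third is non-negative.
\end{proof}

\subsubsection{The density bound}

Let $X$ be a periodic covering for $K$, and let $\delta\in(0,1)$ be the absolute constant of Lemma~\ref{lem:regular} below.
A Delaunay triangle is \textbf{large} if its area is at least $A/2-\delta$, and \textbf{small} otherwise.
A \textbf{defect} at height $y$ is a redundant point or a small triangle of $\cD(y)$.
The total weight of the defects is
\[
W:=W_0+\sum_{\tau\text{ small}}w(\tau).
\]
Throughout, $C$ denotes absolute constants, and the smallness of $\varepsilon$ does not depend on $X$.

\begin{proposition}
\label{prop:bound}
For small $\varepsilon$, we have $\det\Lambda\le MA-\delta W/2$.
If $V(X)=A$, then $W=0$, and $|\tau|=A/2$ whenever $w(\tau)>0$.
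\end{proposition}

The proof rests on two lemmas. The first describes a covering away from its defects.
Let $\df(\tau,y)$ be the number of defects at height $y$ within planar distance $10$ of the triangle $\tau$.

\begin{lemma}
\label{lem:regular}
There is $\delta>0$ such that the following holds for small $\varepsilon$.
Let $\tau$ be a large Delaunay triangle at some height, let $o$ be the centroid of its sites, and let $y\in E_\tau$ satisfy $\df(\tau,y)=0$.
\begin{enumerate}[label=(\alph*)]
\item We have $\tau\in\cD(y)$, and each site of $\tau$ is joined in $\cD(y)$ to every other site within distance $2$.
\item There is a unique frame and numbering of $\tau$ whose sites satisfy $|z_k-(o-m_k)|\le0.01$.
\item The three sections at height $y$ have a common point within distance $0.1$ of $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, \emph{close} refers to errors that tend to zero with $\delta$ and $\varepsilon$.
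By~\eqref{eqn:outer}, a large triangle has circumradius at most $1+2\varepsilon$. So it is close to an equilateral triangle of side $\sqrt3$, the unique shape of maximal area inscribed in the unit circle.
This applies to $\tau$ and to all triangles of $\cD(y)$ within distance $10$ of it.
Exactly six of the latter meet at each site near $\tau$. Therefore, within distance $5$ of $\tau$, the triangulation $\cD(y)$ is close to a congruent copy of the triangulation of $\Gamma$, with the sites in bijection.
As there are no redundant points there, (a) follows. Moreover, all sites other than those of $\tau$ are at distance more than $3/2$ from $o$.

The point $o$ is covered, so $o-z\in(1+2\varepsilon)B$ for some site $z$ of $\tau$.
Since $|o-z|$ is close to $1$, and $B$ meets the unit circle only at $\pm n_k$, the vector $o-z$ is close to one of these six points.
Hence $z_k$ is close to $o-m_k$ for a suitable frame and numbering, which proves (b).

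Finally, consider the triangle with vertices $P_k:=o-m_k/10$. It is covered by the three sections, since no other section reaches it.
The segment from $P_k$ to $(P_k+P_l)/2$ lies in $o-m_k+H$ and avoids the vertices of this hexagon. By Lemma~\ref{lem:inner}, it lies in the $k$th section.
Thus $P_k$ lies in the $k$th section, and the side $P_kP_l$ is covered by the $k$th and $l$th sections.
The Knaster--Kuratowski--Mazurkiewicz lemma states that three closed sets covering a triangle in this way have a common point in it. This proves (c).
\end{proof}

\begin{lemma}
\label{lem:area}
Suppose that a triple $\tau$ and a height $y\in E_\tau$ satisfy (b) and (c) of Lemma~\ref{lem:regular}. Then
\begin{equation}
\label{eqn:area}
|\tau|\le\frac A2\Bigl(1+\frac{2\varepsilon}3(c_1+c_2-1)\Bigr)\Bigl(1-\frac{2\varepsilon}3(\rho-1)\Bigr).
\end{equation}
If $|\tau|=A/2$ and $c_1+c_2\le1$, then $c_1+c_2=\rho=1$ and
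\begin{equation}
\label{eqn:rigid}
z_1+m_1=z_2+m_2,\qquad \ip{z_3+m_3}{m_3}=\ip{z_1+m_1}{m_3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P$ be the common point, and put $p_k:=P-z_k\in m_k+\varepsilon C_k$.
The triangle $p_1p_2p_3$ has area $|\tau|$, and $|p_k-m_k|\le0.11$.
The first two inequalities of $C_1$, respectively $C_2$, are both equalities at
\[
\bar p_1:=m_1+\varepsilon\,(c_1,\,1-c_1,\,-1),\qquad \bar p_2:=m_2+\varepsilon\,(1-c_2,\,c_2,\,-1),
\]
where the vectors are given by their coordinates.
The area is an affine function of $p_1$, and its gradient is within $10^\circ$ of $m_1$. So the gradient is a combination of $3m_1+m_2$ and $3m_1+m_3$ with positive coefficients.
Hence replacing $p_1$ by $\bar p_1$ strictly increases the area, unless $p_1=\bar p_1$.
The same holds for the subsequent replacement of $p_2$ by $\bar p_2$. Now
\[
\bar p_1-\bar p_2=\Bigl(1+\frac{2\varepsilon}3(c_1+c_2-1)\Bigr)(m_1-m_2)
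\]
is orthogonal to $m_3$, and the corresponding altitude is $\ip{p_3-\bar p_1}{m_3}\le\frac32-\varepsilon(\rho-1)$. This proves~\eqref{eqn:area}.

If $|\tau|=A/2$ and $c_1+c_2\le1$, both factors in parentheses in~\eqref{eqn:area} equal $1$, and equality holds at each step.
So $p_1-p_2=m_1-m_2$ and $\ip{p_3-p_1}{m_3}=\frac32$, which is~\eqref{eqn:rigid}.
\end{proof}

For a numbered triple $\tau$, let $J_\tau$ be the projection of $E_\tau$ to the $t$-axis.
Call an endpoint of $J_\tau$ \textbf{pinned} if $t_1\in\{0,1\}$ or $t_2\in\{0,1\}$ there.
At least one endpoint is pinned: if $t_3\in\{0,1\}$ at both ends of a non-degenerate $J_\tau$, then $J_\tau$ has length $1$, and the three $t$-intervals coincide.
At a pinned endpoint, $c_1+c_2\le1$.

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Let $e$ be the unit vector of the $t$-axis. We claim that every large $\tau\in\cD(y)$ with $w(\tau)>0$ satisfies
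\begin{equation}
\label{eqn:charge}
|\tau|-\frac A2\le C\varepsilon\Bigl(\df(\tau,y)+\int_{-1}^1\df(\tau,y+ue)\,du\Bigr).
\end{equation}
If $\df(\tau,y)\ge1$, this follows from $|\tau|\le(1+2\varepsilon)^2A/2$.
Otherwise, $\tau$ is numbered by Lemma~\ref{lem:regular}.
Consider the segment $(y+\R e)\cap E_\tau$, and let $\mu$ be the infimum of the distances from a pinned end of this segment to those of its points at which $\df(\tau,\cdot)=0$.
Then $\mu$ is at most the integral in~\eqref{eqn:charge}.
Since $c$ is Lipschitz and $\rho\ge1$, Lemmas~\ref{lem:regular} and~\ref{lem:area} give $|\tau|-A/2\le C\varepsilon\mu$, as claimed.

Integrate~\eqref{eqn:charge} over the heights at which $\tau\in\cD(y)$, and sum over large $\tau$.
At any one height, only boundedly many large Delaunay triangles lie within planar distance $10$ of a given defect.
Counting by defects, for each fixed $u$, we obtain
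\[
\sum_{\tau\text{ large}}w(\tau)\bigl(|\tau|-A/2\bigr)\le C\varepsilon W.
\]
The remaining terms on the right side of~\eqref{eqn:allocation} add up to at most $-\delta W$. This proves the inequality when $C\varepsilon\le\delta/2$.

If $V(X)=A$, then $W=0$. So~\eqref{eqn:charge} gives $|\tau|\le A/2$ whenever $w(\tau)>0$, and~\eqref{eqn:allocation} forces equality.
\end{proof}

\subsubsection{The case of equality}

\begin{proposition}
\label{prop:equality}
For small $\varepsilon$, no periodic covering for $K$ has $V(X)=A$.
\end{proposition}

Suppose that $X$ is such a covering. Call a triple of positive weight a \textbf{cell}, and call two points \textbf{adjacent} if they belong to a common cell.
By Proposition~\ref{prop:bound}, almost every height is free of defects.
So Lemma~\ref{lem:regular} numbers every cell $\tau$, and $\tau\in\cD(y)$ for almost every $y\in E_\tau$.

The \textbf{overlap} of two adjacent points is the box of heights at which both are present.
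By Lemma~\ref{lem:regular}(a), they span an edge of $\cD(y)$ at almost every such height.
Consequently, on either side of that edge, \emph{the boxes of the cells containing the two points tile their overlap}.
Along a generic axis-parallel line in the overlap, the third point of one cell therefore ends exactly where that of the next cell begins.

\begin{lemma}
\label{lem:cell}
Let $\tau$ be a cell and $y\in E_\tau$.
\begin{enumerate}[label=(\alph*)]
\item If $t_1\in\{0,1\}$ or $t_2\in\{0,1\}$, then $\nm{t_1-t_2}\ge\sigma$ and $0.45\le t_3\le0.55$.
\item If $t_3\in\{0,1\}$, then $g_1+g_2+g_3\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (c) of Lemma~\ref{lem:regular} holds almost everywhere in $E_\tau$, and hence everywhere, because $K$ is closed.
Since $|\tau|=A/2$, Lemma~\ref{lem:area} gives $c_1+c_2=\rho=1$ in the situation of (a). Together with~\eqref{eqn:ranges}, this proves (a).

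Every cell has a pinned endpoint, so every cell satisfies~\eqref{eqn:rigid}.
Write a common point of the three sections at height $y$ as $z_1+m_1+\varepsilon v$.
By~\eqref{eqn:rigid}, $v\in C_1\cap C_2$ and $v_3\le-\rho$. Hence
\[
7\rho\le7(v_1+v_2)\le G_1+G_2.
\]
When $t_3\in\{0,1\}$, we have $7\rho=\frac{41}4-\frac{g_3}{40}$, and (b) follows.
\end{proof}

Call a cell \textbf{central} if $t_3\in\{0,1\}$ and $s_3\in\{0,1\}$ at some point of its box.
Note that differences of local heights are constant on the box of any cell.

\begin{lemma}
\label{lem:central}
In a central cell, $\Delta:=t_1-t_2$ equals $\pm\sigma$, and
\begin{equation}
\label{eqn:step}
s_3-s_2\equiv s_1-s_3+\kappa(\gamma-\Delta)\pmod1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be a central cell, and let $O$ be the overlap of its first and second points.
By~\eqref{eqn:sides}, these are the first and second points of every cell containing both, and the cells on the two sides of their edge have opposite frames.

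\emph{The $t$-direction.}
The projection $I$ of $O$ to the $t$-axis has length $1-|\Delta|$, and at each end of $I$ we have $t_1\in\{0,1\}$ or $t_2\in\{0,1\}$.
One endpoint of $J_\tau$ is pinned, and one has $t_3\in\{0,1\}$.
By Lemma~\ref{lem:cell}(a), these endpoints are distinct, the second is interior to $I$, and $J_\tau$ has length at least $0.45$.
Follow a generic line in the $t$-direction from $E_\tau$ to the other end of $I$, using the cells on the same side as $\tau$.
The last cell has one pinned endpoint, and its other endpoint is interior to $I$, hence has $t_3\in\{0,1\}$. So its length is also at least $0.45$.
Therefore $I$ has length at least $0.9$, and with Lemma~\ref{lem:cell}(a) we get $\sigma\le|\Delta|\le0.1$.

Now take any cell containing the two points, on either side.
Its $t$-range has a pinned endpoint, so it has length at most $0.55$ and is shorter than $I$.
Its box therefore has a facet with $t_3\in\{0,1\}$, and on this facet
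\begin{equation}
\label{eqn:facet}
g_1+g_2+g_3\ge0.
\end{equation}

\emph{The $s$-direction.}
At a point of $E_\tau$ with $t_3,s_3\in\{0,1\}$, write $s_1=1-r$ and $s_2=q$.
There $g_3=0$ and $g_1,g_2\le2\kappa$, so $g_1,g_2\ge-2\kappa$.
The first two entries of the minima~\eqref{eqn:g} give $\nm{q},\nm{r}>0.29$ and $q,r\le0.43$. In particular, $\frac14<q,r<\frac12$.
We may thus parametrize the $s$-range of $O$ by $u\in[-q,r]$, with $s_1=1-r+u$ and $s_2=q+u$.

Take a generic line in the $s$-direction through $E_\tau$.
The cells along it on a given side satisfy $s_3\equiv u-u_0\pmod1$ for a constant $u_0$, and $u_0=0$ on the side of $\tau$.
Apply~\eqref{eqn:facet} to the cells at $u=r$ and $u=-q$. By~\eqref{eqn:end1} and~\eqref{eqn:end2} with $\omega=q+r$,
\begin{equation}
\label{eqn:two ends}
2\nm{r-u_0}\ge q+r-\kappa(\Delta-\gamma),\qquad 2\nm{q+u_0}\ge q+r+\kappa(\Delta-\gamma).
\end{equation}
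For $u_0=0$, these inequalities say that $q-r=\kappa(\Delta-\gamma)$.
This is~\eqref{eqn:step}, since $s_1-s_3\equiv-r$ and $s_3-s_2\equiv-q$.

On the other side, adding the inequalities~\eqref{eqn:two ends} gives $\nm{r-u_0}+\nm{q+u_0}\ge q+r>\frac12$.
If $[-q,r]$ contained no point of $u_0+\Z$, the left side would be at most $1-q-r<\frac12$.
So some cell on that side has a point with $s_3\in\{0,1\}$, and we may take this point on the facet where~\eqref{eqn:facet} holds.
Applying~\eqref{eqn:end3} to this cell and to $\tau$, we find $\lambda\Delta\le\sigma$ for both signs $\lambda$. Hence $|\Delta|=\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equality}]
Call an ordered pair $(x,x')$ of adjacent points a \emph{step} if $z_{x'}-z_x$ is within $0.02$ of $a$ or $b$.
Its \emph{offset} is the $s$-coordinate of $x'-x$ modulo $1$.
Steps exist, and since $X$ is periodic, only finitely many offsets occur.

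Let $(x,x')$ be a step. By~\eqref{eqn:sides}, on one side of their edge the cells have $x$ as first point and $x'$ as third point.
The intersection of two overlapping unit intervals contains an endpoint of each. So the overlap of $x$ and $x'$ contains a vertex of the cube of heights at which $x'$ is present.
A cell on that side whose box contains this vertex is central.
If $x''$ is its second point, then $(x',x'')$ is again a step. By Lemma~\ref{lem:central}, its offset exceeds that of $(x,x')$ by $\kappa\gamma\pm\kappa\sigma$.

Iterating, we obtain an infinite sequence of steps.
Since $\kappa\gamma$ is irrational and $\kappa\sigma$ is rational, their offsets are pairwise distinct. This is a contradiction.
\end{proof}

\subsubsection{Deduction of Theorem~\ref{thm:main}}

By Propositions~\ref{prop:bound} and~\ref{prop:equality}, every periodic covering has density strictly larger than $\vol(K)/A$.
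Taking the infimum gives $\vartheta_T(K)\ge\vol(K)/A$, and the covering of Proposition~\ref{prop:covering} attains this bound. \qed

\section{Unbounded periods in dimension three}

In dimension three, the height is a single number $t$.
We make up for the missing coordinate by letting the columns move slightly in the plane.

\begin{theorem}
\label{thm:three}
For every $N\ge1$, there is a convex body in $\R^3$ with a covering by $4N$ cosets of a lattice that is strictly thinner than every covering by at most $N$ cosets of a lattice.
\end{theorem}

The theorem follows by combining Propositions~\ref{prop:long} and~\ref{prop:short} below and taking $\varepsilon$ small.

\subsection{The body}

We keep the notation of Section~\ref{sec:setting} and the notion of a pinned endpoint, but choose new parameters
\[
L:=4N,\qquad \sigma:=\frac1{16N},\qquad \gamma:=10\sigma-\frac{8\sigma}L\in[8\sigma,10\sigma).
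\]
Constants may now depend on $N$.
Let $\alpha$ be the continuous $1$-periodic function equal to $\min\{1+t,\nm{t}/\sigma\}$ on $[0,1]$, and let $\beta(t):=\min\{0,\nm{t}-\frac12+3\sigma\}$.
For the frame $\lambda$, define concave functions on $[0,1]$ by
\[
f_1(t):=\alpha(\lambda t),\qquad f_2(t):=\alpha(-\lambda t),\qquad f_3(t):=\beta(t)-\tfrac32+\lambda(\tfrac12-\gamma).
\]
Write $F:=f_1(t_1)+f_2(t_2)+f_3(t_3)$ and $h:=\{t_1-t_2\}$.
If $t_1$ or $t_2$ lies in $\{0,1\}$, then $f_1(t_1)+f_2(t_2)=\alpha(\lambda h)$, and so
\begin{equation}
\label{eqn:F}
F\le\lambda(h-\gamma)+\beta(t_3),\qquad\text{with equality if }\nm{h}\ge2\sigma.
\end{equation}

Let $K^\varepsilon$ be the set of $(p,t)\in\R^2\times[0,1]$ such that
\begin{equation}
\ip{p}{u}\le\tfrac12\bigl(1+\varepsilon f_k(t)\bigr)\bigl(1+\ip{u}{m_k}\bigr)
\end{equation}
for both frames, all $k$, and all unit vectors $u$ within $30^\circ$ of $m_k$.
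For small $\varepsilon$ this is a convex body.
Its sections lie between the multiples $1\pm C\varepsilon$ of the body $B'$, the Minkowski average of $H$ and the unit disc.
The body $B'$ lies in the unit disc and meets its boundary only at $\pm n_k$.
For $p$ in a fixed neighborhood of $m_k$,
\begin{equation}
\label{eqn:disc}
p\in K^\varepsilon_t\iff|p|^2\le\bigl(1+\varepsilon f_k(t)\bigr)\ip{p}{m_k}.
\end{equation}

\subsection{A covering with a long period}

\begin{proposition}
\label{prop:long}
For small $\varepsilon$, the body $K^\varepsilon$ has a covering by $L$ cosets of a lattice with $V\ge A-C\varepsilon^2$.
\end{proposition}

\begin{proof}
Let $\xi_\ell:=-3\sigma$ if $L$ divides $\ell$, and $\xi_\ell:=\sigma$ otherwise.
Then $h_\ell:=\{\xi_\ell+\xi_{\ell+1}\}$ equals $1-2\sigma$ twice per period and $2\sigma$ otherwise, so its mean is $\gamma$.
Hence there is an $L$-periodic sequence $(u_\ell)$ with
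\[
\tfrac12(u_\ell+u_{\ell+2})-u_{\ell+1}=h_\ell-\gamma.
\]
Choose $T_\ell$ with $T_{\ell+1}-T_\ell=\frac12+\xi_\ell$.
For $z\in\Gamma$ of level $\ell$, take the column $\{z+\varepsilon u_\ell n_3\}\times(T_\ell+\Z)$.
These columns form $L$ cosets of the lattice generated by $(0,1)$, $(a-b,0)$ and $(La,T_L-T_0)$.

Consider a Delaunay triangle of $\Gamma$ with center $o$, whose vertices have levels $(\ell_1,\ell_2,\ell_3)=(\ell,\ell+2,\ell+1)$.
We claim that $F\ge\lambda(h_\ell-\gamma)$ at every height.
By concavity, it is enough to check the heights at which some $t_k$ lies in $\{0,1\}$.
For $k=1,2$, we have $\beta(t_3)=0$, and equality holds by~\eqref{eqn:F}.
For $k=3$, we have $f_1,f_2\ge\frac32-3\sigma$, so $F\ge1-3\sigma+\lambda(\frac12-\gamma)\ge\lambda(h_\ell-\gamma)$.

Since $\sum_ku_{\ell_k}\ip{n_3}{m_k}=-\lambda(h_\ell-\gamma)$, the claim provides a bounded vector $v$ with $\ip{v-u_{\ell_k}n_3}{m_k}\le f_k(t_k)$ for $k=1,2,3$.
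By~\eqref{eqn:disc}, the point $o+\varepsilon v$ lies in all three sections once each is dilated about its site by the factor $1+C\varepsilon^2$.
As in the proof of Proposition~\ref{prop:covering}, the dilated sections cover the plane.
Contracting the plane by the same factor gives the required covering.
\end{proof}

\subsection{Coverings with a short period}

\begin{proposition}
\label{prop:short}
There is no sequence of coverings $X_j$ for $K^{\varepsilon_j}$, with $\varepsilon_j\downarrow0$, such that each $X_j$ consists of at most $N$ cosets of a lattice and $V(X_j)\ge A-o(\varepsilon_j)$.
\end{proposition}

\begin{proof}
Suppose otherwise. We pass to subsequences freely, and assume that $X_j$ consists of exactly $M\le N$ cosets of $\Lambda_j$.

\emph{The limit.}
The connected torus $\R^3/\Lambda_j$ is covered by $M$ closed sets of bounded diameter. So $\Lambda_j$ has bounded covering radius, and hence a bounded basis.
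Its determinant is bounded below.
We may therefore assume that the bases and the coset representatives converge. This indexes all the $X_j$ and their limit $X$ by $\Z^3\times\{1,\dots,M\}$.

The family $X$ is a covering for $B'\times[0,1]$ with $V(X)\ge A$.
Lemma~\ref{lem:allocation} applies to it with $R=1$, if ties between coinciding points are broken by the coset index.
It shows that, at almost every height, no point is redundant and all Delaunay triangles are equilateral of side $\sqrt3$.
Their centers are covered by translates of $B'$, so the sites form a translate of $\Gamma$.
As before, we call the triples of positive weight in $X$ cells. They have frames and numberings, and $w(\tau)$ is the length of $E_\tau$.

These triangulations are stable under small perturbations of the sites.
So the weights $w_j(\tau)$ in $X_j$ converge to $w(\tau)$ for every triple $\tau$ of indices, by dominated convergence.
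Only finitely many classes of triples ever have positive weight.

\emph{The first variation.}
Let $Q_j(\tau)$ be the sum of the squared side lengths of $\tau$ in $X_j$, and put $\eta_j(\tau):=(Q_j(\tau)-9)/(6\varepsilon_j)$.
We use two elementary facts: $|\tau|\le Q_j(\tau)/(4\sqrt3)$, which is Weitzenb\"ock's inequality, and $Q_j(\tau)\le3\sum_k|P-z_k|^2$ for every point $P$.
The second, applied to the circumcenter, gives $\eta_j(\tau)\le C$ whenever $w_j(\tau)>0$.
The first, together with~\eqref{eqn:allocation}, gives $\sum_\tau w_j(\tau)\eta_j(\tau)\ge-o(1)$.
Thus we may assume that $\eta_j(\tau)$ has a finite limit $\eta(\tau)$ for every cell, and the sum of $w(\tau)\eta(\tau)$ over all cells is non-negative.

Now $Q_j-9$ is a sum of contributions of the three edges. At almost every height, each edge of the triangulation of $X$ lies in one cell of each frame.
So the two frames contribute equally to this sum, and
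\begin{equation}
\label{eqn:each frame}
\sum_{\tau\text{ of frame }\lambda}w(\tau)\eta(\tau)\ge0\qquad\text{for }\lambda=\pm1.
\end{equation}

We next show that $\eta(\tau)\le F$ everywhere on $E_\tau$.
Fix a generic height in $E_\tau$. Around the $k$th site of $\tau$ in $X_j$, draw the disc of radius $1+\varepsilon_jf_k(t_k)$, and let $P_j$ be the point of equal power with respect to the three discs.
It converges to the center of the cell, so for large $j$ it must be covered by one of the three sections.
By~\eqref{eqn:disc}, it lies in one of the discs, and hence in all three.
Therefore $Q_j(\tau)\le3\sum_k(1+\varepsilon_jf_k(t_k))^2$. Letting $j\to\infty$ gives $\eta(\tau)\le F$ at generic heights, and everywhere by continuity.

\emph{The contradiction.}
Fix a point $x$ of $X$ and a frame.
The intervals $E_\tau$ of the cells of that frame with first point $x$ tile the unit interval on which $x$ is present.
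On this interval, $t_1-t_2$ and $t_1-t_3$ are constant modulo $1$, because each neighboring site is occupied exactly once at almost every height.
The number $h(x):=\{t_1-t_2\}$ is the same for both frames, by~\eqref{eqn:sides}.

Evaluating $F$ at a pinned endpoint and using~\eqref{eqn:F}, we get $\eta(\tau)\le\lambda(h(x)-\gamma)$ for each of these cells.
By~\eqref{eqn:each frame}, $\lambda\sum_x(h(x)-\gamma)\ge0$ for both signs. Hence
\begin{equation}
\label{eqn:mean}
\frac1M\sum_xh(x)=\gamma,
\end{equation}
and $\eta(\tau)=\lambda(h(x)-\gamma)$ for every cell.
By~\eqref{eqn:F} again, $\beta(t_3)=0$, that is $|t_3-\frac12|\le3\sigma$, at every pinned endpoint.
Applying this where $t_1=0$ and where $t_1=h(x)$, we obtain $\nm{h(x)}\le6\sigma$.
So the left side of~\eqref{eqn:mean} is either at most $6\sigma$ or at least $(1-6\sigma)/N\ge10\sigma$.
This contradicts $8\sigma\le\gamma<10\sigma$.
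\end{proof}

\end{document}
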